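\documentclass[10pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\title{Exact flow-augmentation: Counting cuts and feedback sets in directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an exact form of directed flow-augmentation. Given a directed graph $G$, vertices $s,t$, and an integer $k$, we compute a family of supergraphs of $G$ whose sets of \emph{minimum} $st$-cuts \emph{partition} the minimal $st$-cuts of size $k$ in $G$. The size of the family is bounded by a function of $k$ alone.

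We use it to prove that the following counting problems are fixed-parameter tractable when parameterized by $k$:
\begin{enumerate}
\item counting the feedback vertex sets, or the feedback arc sets, of size $k$ in a directed graph;
\item counting the $st$-cuts of size $k$ in a directed graph, that is, computing the low-order coefficients of the two-terminal reliability polynomial.
\end{enumerate}
The algorithms are exact and deterministic. We also obtain, for every fixed $k$, an oracle of linear size and constant query time for $st$-reachability under $k$ arc failures. Ahi, Choudhary, Pande, Pushpraj, and Saggi asked for such an oracle and constructed one with a logarithmic overhead in both bounds.
\end{abstract}

\section{Introduction}

Much is known about finding a small cut or a small feedback set in a directed graph. \textsc{Directed Feedback Vertex Set} is fixed-parameter tractable (FPT) by the theorem of Chen, Liu, Lu, O'Sullivan, and Razgon~\cite{CLLOR}. Its weighted version, and that of \textsc{$st$-Cut}, are FPT by the flow-augmentation technique of Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{KKPW}. This paper asks whether the solutions can also be \emph{counted} in FPT time. Such counts are classic objects: the numbers of $k$-arc sets that separate $s$ from $t$ are the coefficients of the two-terminal unreliability of a network. Provan and Ball~\cite{PB} proved that already counting minimum $st$-cuts is \#P-complete, which makes the size $k$ a natural parameter.

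In undirected graphs, treewidth gives a positive answer. A graph with a feedback vertex set of size $k$ has treewidth at most $k+1$. All minimal $st$-cuts of size at most $k$ are preserved in a graph of bounded treewidth by the theorem of Marx, O'Sullivan, and Razgon~\cite{MOR}. In both cases one can then count by dynamic programming~\cite{ALS}. Berg\'e, Mouscadet, Rimmel, and Tomasik~\cite{BMRT} gave a direct FPT algorithm that counts minimum cuts in undirected graphs.

For general directed graphs, as far as we are aware, no FPT algorithm was known for either problem. Important separators and shadow removal~\cite{CLLOR,CHM} replace a solution by a better one, and so lose track of almost all solutions. Flow-augmentation keeps them. Its deterministic version~\cite{KKPW} lists $2^{\Oh(k^4\log k)}(\log n)^{\Oh(k^3)}$ supergraphs such that each minimal $st$-cut of size at most $k$ is a minimum cut in one of them. Three obstacles remain. First, a cut is covered an unknown number of times, and the list is too long for inclusion--exclusion. Second, the supergraphs may have minimum cuts that are not minimal in the original graph. Third, one set of $k$ arcs may contain several minimal cuts. Imposing two unrelated cut conditions at once is \textsc{Directed Multicut} with two terminal pairs, whose weighted version is $W[1]$-hard~\cite{HJLMPSS}.

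We first remove the dependence on $n$ from the length of the list.

\begin{theorem}\label{thm:cover}
Given a directed graph $G$, vertices $s,t$, and an integer $k$, one can compute in time $2^{\Oh(k^4\log k)}|G|^{\Oh(1)}$ a family $\cA$ of $2^{\Oh(k^4\log k)}$ subsets of $V(G)\times V(G)$ such that every minimal $st$-cut of size at most $k$ is a minimum $st$-cut of $G+A$ for some $A\in\cA$.
\end{theorem}

Here $G+A$ is obtained from $G$ by adding the pairs of $A$ as undeletable arcs, and $|G|$ is the size of $G$. Applying Theorem~\ref{thm:cover} once more, to auxiliary graphs, we turn the cover into a partition.

\begin{theorem}\label{thm:partition}
Given a directed graph $G$, vertices $s,t$, and an integer $k\ge1$, one can compute in time $2^{2^{\Oh(k^4\log k)}}|G|^{\Oh(1)}$ a family $\cA$ of $2^{2^{\Oh(k^4\log k)}}$ subsets of $V(G)\times V(G)$ such that the sets of minimum $st$-cuts of the graphs $G+A$, $A\in\cA$, partition the set of minimal $st$-cuts of size $k$ in $G$.
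\end{theorem}

Both theorems are proved in Section~\ref{sec:aug}, and both allow undeletable arcs in $G$.

\paragraph{Applications}
Our main result settles the counting question.

\begin{theorem}\label{thm:main}
Given a directed graph $G$ and an integer $k$, each of the following can be computed deterministically in time $2^{2^{k^{\Oh(1)}}}|G|^{\Oh(1)}$:
\begin{enumerate}[(i)]
\item the number of $st$-cuts of size $k$, and the number of minimal ones, for given $s$ and $t$;
\item the number of feedback vertex sets of size $k$, and the number of feedback arc sets of size $k$.
\end{enumerate}
\end{theorem}

The third obstacle is overcome by a cancellation. We write the condition ``$F$ is a solution'' as a signed sum over \emph{nested} sequences of minimal cuts contained in $F$, so crossing cuts never have to be considered together. Some special property of this kind is needed. We show in Section~\ref{ss:hard} that counting is $W[1]$-hard for \textsc{$3$-Chain SAT}, although its weighted optimization version is FPT~\cite{KKPW}.

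Counting also handles requirements that paths be \emph{preserved}.

\begin{corollary}\label{cor:uncut}
Given a directed graph $G$, a vertex $s$, sets $U,T\subseteq V(G)$, and an integer $k$, one can count in time $2^{|U|}2^{2^{k^{\Oh(1)}}}|G|^{\Oh(1)}$ the sets of $k$ arcs after whose deletion $s$ reaches every vertex of $U$ and no vertex of $T$.
\end{corollary}

Finally, $st$-reachability under two failures has an oracle of linear size and constant query time~\cite{Cho}. Ahi, Choudhary, Pande, Pushpraj, and Saggi~\cite{ACPPS} asked whether the same holds for $k\ge3$ failures. Using~\cite{KKPW}, they achieved size $\Oh(n\log n)$ and query time $\Oh(\log n)$ for fixed $k$. With Theorem~\ref{thm:cover}, their approach loses neither logarithm.

\begin{corollary}\label{cor:oracle}
For every simple $n$-vertex directed graph $G$, vertices $s,t$, and integer $k$, there is a deterministic data structure of $2^{\Oh(k^4\log k)}n$ words that, given a set $F$ of at most $k$ arcs, decides in time $2^{\Oh(k^4\log k)}$ whether $s$ reaches $t$ in $G-F$.
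\end{corollary}

\paragraph{Related work and borrowed ideas}
Our proof of Theorem~\ref{thm:cover} is self-contained, but its plan comes from~\cite{KKPW}. That paper introduced reachability patterns, the sequence of mincuts built from leaders, and the recursion into the stretch between two untouched mincuts. It treats the more general star cuts and selects the stretches by color-coding. For minimal cuts we can augment all stretches at once, and a direct construction (Claim~\ref{cl:twice}) handles the cuts that meet every flow path once.

The lattice of minimum cuts is described by Picard and Queyranne~\cite{PQ}. Hatzel et al.~\cite{HJLMPSS} encode it, after flow-augmentation, by monotone binary constraints. We sum over such constraints with the elimination method that Chan~\cite{Chan} developed for Klee's measure problem. Lemma~\ref{lem:twins} adapts the filtering step for bundled cuts from~\cite{KKPW}, and the passage from feedback sets to skew multicuts follows~\cite{CLLOR}. Our two signed identities are instances of Hall's chain formula and of reciprocity for order polynomials; see~\cite{Stanley}.

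In other directions, Anand, Saranurak, and Wang~\cite{ASW} recently gave a rooted version of flow-augmentation, and Galby, Sharma, and van der Steenhoven~\cite{GSS} extended treewidth reduction to Eulerian digraphs.

\section{Preliminaries}

\subsection{Cuts, sides, flows}

A \emph{network} is a directed multigraph $G$ with two distinct vertices $s,t$, in which every arc is \emph{soft} (deletable) or \emph{crisp}. The arcs added in $G+A$ are crisp. Paths are simple and may have length zero. We write $\delta(X)$ for the set of arcs leaving a vertex set $X$.

A \emph{cut} is a set $Z$ of soft arcs such that $G-Z$ has no path from $s$ to $t$. A \emph{mincut} is a cut of the minimum size $\lambda(G)$; we put $\lambda(G)=\infty$ if there is no cut. A cut $Z$ is inclusion-wise minimal if and only if, in $G-Z$, the tail of each arc of $Z$ is reachable from $s$ and its head reaches $t$. Let $R(Z)$ be the set of vertices reachable from $s$ in $G-Z$. For a cut $Z$ we have $\delta(R(Z))\subseteq Z$, with equality if $Z$ is minimal.

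A \emph{side} is a set $X$ with $s\in X$ and $t\notin X$ that no crisp arc leaves. We also call it a side of the cut $\delta(X)$. A side is \emph{lean} if $\delta(X)$ is a minimal cut. Equivalently, every arc $(u,v)\in\delta(X)$ has a \emph{feeding path} from $s$ to $u$ inside $X$ and an \emph{escape path} from $v$ to $t$ outside $X$. A side \emph{respects} $A$ if no pair of $A$ leaves it. A lean side that respects $A$ is a lean side of $G+A$. If $\lambda(G)$ is finite, then $\lambda(G+A)>\lambda(G)$ if and only if no mincut side of $G$ respects $A$.

For finite $\lambda=\lambda(G)$, a \emph{maximum flow} consists of paths $P_1,\dots,P_\lambda$ from $s$ to $t$, no two of which share a soft arc. Their vertices and arcs are the \emph{flow vertices} and \emph{flow arcs}. The \emph{residual arcs} are the crisp arcs, the soft arcs outside the flow, and the reverses of the flow arcs. We use the following standard facts~\cite{PQ}. The mincut sides are exactly the sets that contain $s$, avoid $t$, and are left by no residual arc. They are closed under union and intersection. A mincut side $M$ meets each $P_i$ in a prefix, and $\delta(M)$ consists of one arc of each $P_i$.

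\subsection{Monotone constraints and their summation}

Consider variables $x_a\in[n_a]$ for $a\in[k]$, where $k\geq 1$. A \emph{monotone constraint} is an inequality $f(x_a)\le g(x_b)$ with nondecreasing integer functions $f,g$; we allow $a=b$. A \emph{system} is a conjunction of monotone constraints, and we identify it with its set of solutions. It can be written with a single constraint $x_b\ge\varphi_{ab}(x_a)$ for each ordered pair $(a,b)$, where $\varphi_{ab}\colon[n_a]\to[n_b+1]$ is nondecreasing. A \emph{sublattice} is a set of vectors closed under coordinatewise minimum (meet) and maximum (join). The first two parts of the next lemma are well known; see~\cite{Topkis}.

\begin{lemma}\label{lem:systems}
The following statements hold.
\begin{enumerate}[(a)]
\item Every system is a sublattice. Its least solution above a given vector, if there is one, can be found in polynomial time.
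\item Every sublattice is a system, which can be read off from its least members with $x_a\ge p$, over all $a$ and $p$.
\item Given $N$ systems, one can partition $[n_1]\times\dots\times[n_k]$ into at most $(k^2+1)^N$ systems, each contained in or disjoint from every given one, in polynomial time per part.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), nondecreasing functions commute with minimum and maximum. To find the least solution, raise $x_b$ to $\varphi_{ab}(x_a)$ while some constraint is violated.

For (b), let $\varphi_{ab}(p)$ be the $b$-th coordinate of the least member with $x_a\ge p$, or $n_b+1$ if there is no such member. All members satisfy this system. Conversely, if $y$ satisfies it, then for each $a$ the least member with $x_a\ge y_a$ exists and is at most $y$. The join of these $k$ members is $y$.

For (c), the negation of $f(x_a)\le g(x_b)$ is the monotone constraint $g(x_b)+1\le f(x_a)$. For each given system, split according to its first violated constraint, if any.
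\end{proof}

By (b), restricting one variable to an arbitrary set of values is also a system. The next lemma is Chan's elimination argument~\cite{Chan}.

\begin{lemma}\label{lem:sum}
Given a system $\cC$ and functions $w_a$ from $[n_a]$ to a commutative ring, the sum $\sum_{x\in\cC}\prod_a w_a(x_a)$ can be computed with $2^{\Oh(k\log k)}(\sum_a n_a)^{\Oh(1)}$ operations.
\end{lemma}
\begin{proof}
The case $k=1$ is trivial. Otherwise, absorb the constraint that involves only $x_k$ into $w_k$. The other constraints on $x_k$ read
\[\max_{a<k}f_a(x_a)\le x_k\le\min_{b<k}g_b(x_b),\]
with nondecreasing functions $f_a\geq 1$ and $g_b\leq n_k$. Split the sum according to the first $a$ attaining the maximum and the first $b$ attaining the minimum, and require $f_a(x_a)\le g_b(x_b)$. All these conditions are monotone constraints. Under them, the sum over $x_k$ equals $W(g_b(x_b))-W(f_a(x_a)-1)$, where $W(p)=\sum_{q\le p}w_k(q)$. Each of the two terms depends on one variable. We are thus left with at most $2k^2$ sums of the same form in $k-1$ variables.
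\end{proof}

\section{Exact Flow-Augmentation}\label{sec:aug}

Fix an integer $k$. Let $G$ be a network with a maximum flow $P_1,\dots,P_\lambda$, where $\lambda\le k$. A \emph{raising family} for $G$ is a family $\cB$ of sets of pairs of flow vertices such that:
\begin{enumerate}[(R1)]
\item $\lambda(G+A)>\lambda$ for every $A\in\cB$;
\item every lean side $X$ with $\lambda<|\delta(X)|\le k$ respects some $A\in\cB$.
\end{enumerate}

\begin{lemma}\label{lem:raise}
A raising family of size $2^{\Oh(k^3\log k)}$ can be computed in time $2^{\Oh(k^3\log k)}|G|^{\Oh(1)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
If $\lambda(G)>k$, return the empty family. Otherwise return $\emptyset$ together with all sets $A\cup A'$, where $A$ belongs to the raising family and $A'$ belongs to the family computed recursively for $G+A$. The recursion has depth at most $k+1$. If $Z$ is a minimal cut of size at most $k$, then $R(Z)$ is lean. By (R2) we can follow sets that it respects until the flow value reaches $|Z|$.
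\end{proof}

We prove Lemma~\ref{lem:raise} in Sections~\ref{ss:patterns}--\ref{ss:analysis}. If $\lambda=0$, the only minimal cut is empty and we take $\cB=\emptyset$. So assume $\lambda\geq1$.

\subsection{Patterns and the sequence of mincuts}\label{ss:patterns}

Let $M^-$ and $M^+$ be the least and the largest mincut side. The vertices of $M^+\setminus M^-$ are \emph{inner}. These are the vertices that are not residually reachable from $s$ and do not residually reach $t$. Let $G^\circ$ be the subgraph of $G$ that they induce.

The \emph{pattern} $H$ is the set of pairs $(i,j)$ such that some residual path leads from an inner vertex of $P_i$ to an inner vertex of $P_j$. Let $I=\{i\mid(i,i)\in H\}$ index the paths that have an inner vertex. For $L\subseteq I$, let $P_L$ be the set of inner vertices of the paths $P_i$, $i\in L$. We call $L$ \emph{closed} if $i\in L$ and $(i,j)\in H$ imply $j\in L$.

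\begin{claim}\label{cl:closed}
If $L$ is closed, then $G^\circ$ has no path from $P_L$ to $P_{I\setminus L}$.
\end{claim}
\begin{proof}
A common vertex of the two sets would be a residual path of length zero, so they are disjoint. Hence no flow arc joins them. A shortest path between them has no flow vertex in its interior, so it uses no flow arc. It is therefore residual, which contradicts that $L$ is closed.
\end{proof}

If $H\neq\emptyset$, we define mincut sides $M_0\subsetneq M_1\subsetneq\dots\subsetneq M_\ell$, starting from $M_0=M^-$. Given $M_a$, the \emph{leader} of $(i,j)\in H$ is the first vertex of $P_i$ in $M^+\setminus M_a$ that residually reaches a vertex of $P_j$ outside $M_a$. If some pair has no leader, we stop with $\ell=a$. Otherwise, $M_{a+1}$ consists of $M_a$ and everything residually reachable from the leaders.

The sets $B_a=M_{a+1}\setminus M_a$, $0\le a<\ell$, are the \emph{blocks}. No residual arc leaves $M_a$ or $M_{a+1}$. Hence every block contains, for each $(i,j)\in H$, a whole residual path from $P_i$ to $P_j$. In particular, a block meets each $P_i$ with $i\in I$ in a nonempty subpath.

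\subsection{Recursion structure and initial sets}

The construction is recursive. Every recursive call has smaller $\lambda$, or the same $\lambda$ and smaller $|H|$. We start by putting the following \emph{initial sets} into $\cB$:
\begin{itemize}
\item $\{(v,t)\}$, for every tail $v$ of an arc of $\delta(M^-)$;
\item $\{(s,v)\}$, for every head $v$ of an arc of $\delta(M^+)$;
\item $A_{ij}=\{(\psi_j(u),v)\mid(u,v)\text{ is an arc of }P_i\}$, for all $i,j\in[\lambda]$, where $\psi_j(u)$ is the last vertex of $P_j$ that is residually reachable from $u$.
\end{itemize}
The vertex $\psi_j(u)$ exists because $u$ residually reaches $s$. Sets of the first two kinds clearly satisfy (R1). For the third kind, every mincut side $M$ is left by some arc $(u,v)$ of $P_i$, and then $\psi_j(u)\in M$.

Until the end of Section~\ref{ss:combine}, let $X$ be a lean side with $\lambda<|\delta(X)|\le k$ that respects no initial set, and let $Z=\delta(X)$. All tails of $\delta(M^-)$ lie in $X$, and no head of $\delta(M^+)$ does. Therefore
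\begin{equation}\label{eq:stay}
\text{feeding paths stay inside $M^+$, and escape paths stay outside $M^-$.}
\end{equation}
If $i\notin I$, then $P_i$ has an arc that leaves both $M^-$ and $M^+$. This arc belongs to $Z$, and by~\eqref{eq:stay} it is the only arc of $Z$ on $P_i$.

\begin{claim}\label{cl:twice}
Some path $P_i$ with $i\in I$ contains two arcs of $Z$.
\end{claim}
\begin{proof}
Otherwise $X$ meets every flow path in a prefix, and some $e\in Z$ is not a flow arc. Let $y$ be the last flow vertex on a feeding path of $e$, and let $z$ be the first flow vertex on an escape path of $e$. Say that $y$ lies on $P_i$ and $z$ lies on $P_j$. Then $y\in X$, $z\notin X$, and $y$ residually reaches $z$.

Consider an arc $(u,v)$ of $P_i$ with $v\notin X$. The vertex $u$ is not before $y$ on $P_i$, so it residually reaches $y$, and hence $z$. Thus $\psi_j(u)$ is not before $z$ on $P_j$, which gives $\psi_j(u)\notin X$. So $X$ respects $A_{ij}$, a contradiction.
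\end{proof}

In particular, if $H=\emptyset$, then the initial sets already form a raising family. From now on $H\ne\emptyset$.

\subsection{Windows}

Put $d=4k+1$. The algorithm goes over all triples $(\rho,L,L')$, where $\rho$ is a residue modulo $d$ and $L'\subsetneq L\subseteq I$ are closed. Fix such a triple and let $D=L\setminus L'$.

Let $W_1\subsetneq\dots\subsetneq W_m$ be the sets $M_a$ with $1\le a<\ell$ and $a\equiv\rho\pmod d$. Put $W_0=M^-$ and $W_{m+1}=M^+$. Each difference $W_{\beta+1}\setminus W_\beta$ contains a block or all inner vertices, so it meets every $P_i$ with $i\in I$.

Let $V_D$ be the set of inner vertices that, in $G^\circ$, are not reachable from $P_{L'}$ and do not reach $P_{I\setminus L}$. By Claim~\ref{cl:closed}, it contains $P_D$. It contains no vertex of a path $P_i$ with $i\notin D$.

For $0\le\beta\le m$, the \emph{window} $G_\beta$ is the network that consists of:
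\begin{itemize}
\item the subgraph of $G$ induced by $V_D\cap(W_{\beta+1}\setminus W_\beta)$, a new source $s_\beta$, and a new sink $t_\beta$;
\item for each $i\in D$, the arc of $P_i$ leaving $W_\beta$, with its tail moved to $s_\beta$;
\item for each $i\in D$, the arc of $P_i$ leaving $W_{\beta+1}$, with its head moved to $t_\beta$.
\end{itemize}
The corresponding subpaths of $P_i$, $i\in D$, form a maximum flow of $G_\beta$. We compute a raising family $\cB_\beta$ for every window. If $|D|<\lambda$, this is simply a recursive call.

Suppose that $D=[\lambda]$, so $V_D$ consists of all inner vertices. Call an index $a$ \emph{local} if $B_a\subseteq W_{\beta+1}\setminus W_\beta$, or if $\beta=m$ and $a=\ell$. The local indices are at most $d+1$ consecutive integers, and the least one satisfies $M_a=W_\beta$. For a local $a$ and $j\in[\lambda]$, let $C_{a,j}$ consist of:
\begin{itemize}
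\item the pairs $(s_\beta,v)$, for all tails $v$ of arcs of $\delta(M_a)$ that lie in $G_\beta$;
\item if $a<\ell$, the pair $(z,t_\beta)$, where $z\in B_a$ is the tail of the arc of $P_j$ leaving $M_{a+1}$.
\end{itemize}

\begin{claim}\label{cl:local}
Every lean side $Y$ of $G_\beta$ with $|\delta(Y)|>\lambda$ respects some $C_{a,j}$.
\end{claim}
\begin{proof}
Take the largest local $a$ such that $Y$ respects the pairs of the first kind. It exists, since the least local index has no such pairs. If $a=\ell$, we are done. If $a+1$ is local, a suitable $j$ exists by the choice of $a$. In the remaining case $M_{a+1}=W_{\beta+1}$. If there were no suitable $j$, then $\delta(Y)$ would properly contain the $\lambda$ arcs entering $t_\beta$, so it would not be a minimal cut.
\end{proof}

\begin{claim}\label{cl:progress}
If $\lambda(G_\beta+C_{a,j})=\lambda$, then the pattern $H'$ of $G'=G_\beta+C_{a,j}$ is a proper subset of $H$.
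\end{claim}
\begin{proof}
A residual path between inner vertices of $G'$ avoids $s_\beta$ and $t_\beta$. It is therefore a residual path between inner vertices of $G$, and $H'\subseteq H$.

Suppose that $H'=H$. The flow vertices of $G'$ in $M_a$ are residually reachable from $s_\beta$, so the inner flow vertices of $G'$ lie outside $M_a$. Hence every pair $(i,i')\in H$ has a leader for $M_a$, and this leader is at or before an inner vertex of $G'$ on $P_i$. In particular $a<\ell$. The vertex $z$ from the definition of $C_{a,j}$ is residually reachable within $B_a$ from a leader. So some inner vertex of $G'$ residually reaches $t_\beta$, which is impossible.
\end{proof}

For every $a$ and $j$, we put $C_{a,j}$ into $\cB_\beta$ if it raises the flow value of $G_\beta$. Otherwise we recurse on $G_\beta+C_{a,j}$ and put $C_{a,j}\cup A'$ into $\cB_\beta$ for every returned $A'$. By Claim~\ref{cl:local}, the result is a raising family.

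\subsection{Combining the windows}\label{ss:combine}

For $1\le\beta\le m$, let $U_\beta$ be the set of endpoints of the arcs by which the paths $P_i$, $i\in D$, leave $W_\beta$. Let $U_0$ consist of $s$ and the tails of the corresponding arcs for $W_0$. Let $U_{m+1}$ consist of $t$ and the heads of the corresponding arcs for $W_{m+1}$. We view the members of $\cB_\beta$ as sets of pairs in $G$, by replacing $s_\beta$ with a vertex of $U_\beta$ and $t_\beta$ with a vertex of $U_{\beta+1}$.

The families $\cB_\beta$ are nonempty. Repeat members so that all of them become lists of the same length. For each position $c$, we put into $\cB$ the set
\begin{equation}\label{eq:combine}
A=\bigcup_{\beta=0}^{m+1}(U_\beta\times U_\beta)\ \cup\ \bigcup_{\beta=0}^{m}A_\beta,\qquad\text{where $A_\beta$ is the $c$-th member of $\cB_\beta$.}
\end{equation}
The same position is used in all windows, so their number does not affect $|\cB|$. This completes the construction.

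If a side $Y$ of $G$ contains $U_\beta$ and avoids $U_{\beta+1}$, then $Y_\beta=\{s_\beta\}\cup(Y\cap V(G_\beta))$ is a side of $G_\beta$. Its cut consists of the arcs of $\delta(Y)$ present in $G_\beta$. Moreover, $Y_\beta$ respects $A_\beta$ if and only if $Y$ does.

\begin{claim}
Every set~\eqref{eq:combine} satisfies (R1).
\end{claim}
\begin{proof}
Suppose that a mincut side $Y$ respects $A$. Each $U_\beta$ lies inside or outside $Y$. Since $s\in U_0$ and $t\in U_{m+1}$, there is a $\beta$ such that $Y$ contains $U_\beta$ and avoids $U_{\beta+1}$. The window contains no soft arc of a path $P_i$ with $i\notin D$, so $|\delta(Y_\beta)|\le|D|$. As $Y_\beta$ respects $A_\beta$, this contradicts (R1) for $\cB_\beta$.
\end{proof}

It remains to find a triple and a position for which $X$ respects $A$. Call a block \emph{quiet} if it contains no endpoint of an arc of $Z$ and no endpoint of a flow arc entering $X$. Every flow path leaves $X$ more often than it enters $X$, so at most $4k$ blocks are not quiet. Choose $\rho$ so that all blocks $B_a$ with $a\equiv\rho\pmod d$ are quiet.

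Let $1\le\beta\le m$ and $W_\beta=M_a$. For $i\in I$, the part of $P_i$ in $B_a$, together with the arc by which $P_i$ leaves $W_\beta$, lies entirely inside or entirely outside $X$. Let $L_\beta$ be the set of those $i$ for which it lies inside. No residual arc within $B_a$ leaves $X$, and $B_a$ contains a residual path for every pair of $H$. Hence $L_\beta$ is closed. Put $L_0=I$ and $L_{m+1}=\emptyset$.

\begin{claim}\label{cl:cross}
Let $e=(u,v)\in Z$ and $0\le\beta\le m+1$.
\begin{enumerate}[(a)]
\item If $u\notin W_\beta$, then every feeding path of $e$ ends with an arc of $\delta(W_\beta)$ on some $P_j$ with $j\in L_\beta$, followed by a path in $M^+\setminus W_\beta$.
\item If $v\in W_\beta$, then every escape path of $e$ begins with a path in $W_\beta\setminus M^-$, followed by an arc of $\delta(W_\beta)$ on some $P_j$ with $j\in I\setminus L_\beta$.
\end{enumerate}
\end{claim}
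\begin{proof}
Take the last arc of $\delta(W_\beta)$ on the feeding path, or the first one on the escape path. It is a flow arc outside $Z$, so it lies on some $P_j$ with $j\in I$. It lies inside $X$ in the first case and outside $X$ in the second. The rest follows from~\eqref{eq:stay}.
\end{proof}

For $i\in I$, choose $\alpha(i)$ with $i\in L_{\alpha(i)}\setminus L_{\alpha(i)+1}$. By Claims~\ref{cl:closed} and~\ref{cl:cross}, every arc of $Z$ on $P_i$ has its head outside $W_{\alpha(i)}$ and its tail in $W_{\alpha(i)+1}$. Consequently,
\begin{equation}\label{eq:prefix}
V(P_i)\cap W_{\alpha(i)}\ \subseteq\ V(P_i)\cap X\ \subseteq\ W_{\alpha(i)+1}.
\end{equation}
Thus $i\in L_\beta$ if and only if $\beta\le\alpha(i)$, and the sets $L_\beta$ decrease.

Let $\alpha=\alpha(i)$ for the path $P_i$ given by Claim~\ref{cl:twice}, and consider the triple $(\rho,L,L')$ with $L=L_\alpha$ and $L'=L_{\alpha+1}$. Then $D=\{j\in I\mid\alpha(j)=\alpha\}$. The set $U_\beta$ lies inside $X$ for $\beta\le\alpha$ and outside $X$ for $\beta>\alpha$. The members of $\cB_\beta$ involve only flow vertices of $G_\beta$. So~\eqref{eq:prefix} shows that, for $\beta\neq\alpha$, the side $X$ respects \emph{all} members of $\cB_\beta$. By the next claim and (R2), it also respects some member of $\cB_\alpha$. Taking the position of that member proves (R2) for $\cB$.

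\begin{claim}
The side $X_\alpha$ of $G_\alpha$ is lean, and $|D|<|\delta(X_\alpha)|\le k$.
\end{claim}
\begin{proof}
The window contains all arcs of $Z$ on the paths $P_j$, $j\in D$, and one of these paths has two of them. This gives the bounds. Now let $e=(u,v)\in\delta(X_\alpha)$.

Suppose that $u\ne s_\alpha$. Let $Q$ be the path in $M^+\setminus W_\alpha$ given by Claim~\ref{cl:cross}(a). It starts on some $P_j$ with $j\in L$. By Claim~\ref{cl:closed}, no vertex of $Q$ reaches $P_{I\setminus L}$ in $G^\circ$. None is reachable from $P_{L'}$, since $u\in V_D$. Hence $Q$ lies in $V_D$ and $j\in D$. Moreover, $Q$ stays in $W_{\alpha+1}$. This is clear for $\alpha=m$. For $\alpha<m$, every arc of $\delta(W_{\alpha+1})$ inside $X$ has its tail in $P_{L'}$, which is disjoint from $V_D$. So $Q$ extends to a feeding path in $G_\alpha$.

Suppose that $v\ne t_\alpha$. Let $Q$ be the path in $W_{\alpha+1}\setminus M^-$ given by Claim~\ref{cl:cross}(b). It ends on some $P_j$ with $j\in I\setminus L'$. No vertex of $Q$ is reachable from $P_{L'}$ by Claim~\ref{cl:closed}, and none reaches $P_{I\setminus L}$ since $v\in V_D$. Again $Q$ lies in $V_D$ and $j\in D$. Moreover, $Q$ avoids $W_\alpha$. This is clear for $\alpha=0$. For $\alpha>0$, the path ends outside $W_\alpha$, and every arc of $\delta(W_\alpha)$ outside $X$ has its head in $P_{I\setminus L}$. So $Q$ extends to an escape path in $G_\alpha$.
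\end{proof}

\subsection{Size and running time analysis}\label{ss:analysis}

Let $f(\lambda,h)\geq 1$ bound the size of the output for flow value $\lambda$ and $|H|\le h$. Let $f(\lambda)$ bound it for all flow values up to $\lambda$. We have $f(\lambda,0)=\Oh(k^2)$. For $h\ge1$, the construction gives
\[
f(\lambda,h)\le 2\lambda+\lambda^2+d\cdot3^\lambda f(\lambda-1)+d(d+1)\lambda\, f(\lambda,h-1).
\]
Since $h\le k^2$, we get $f(\lambda)\le2^{\Oh(k^2\log k)}f(\lambda-1)$, and hence $f(k)\le2^{\Oh(k^3\log k)}$.

For one triple, every arc of $G$ occurs in at most two windows. The windows therefore have total size $\Oh(|G|)$, also after one set $C_{a,j}$ is added to each. The same recurrence, with its coefficients multiplied by a constant, bounds the total size of all networks in the recursion by $2^{\Oh(k^3\log k)}|G|$. Each call takes time polynomial in the sizes of its input and output. Lemma~\ref{lem:raise} follows.

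\subsection{Cells}

Let $\lambda(G+A)=k\ge1$, and fix a maximum flow $P_1,\dots,P_k$ of $G+A$. Number the soft arcs of $P_a$ by $1,\dots,n_a$ along the path. A mincut $Z$ of $G+A$ has exactly one arc $Z_a$ on each $P_a$, and we identify $Z$ with the vector $x$ of the numbers of these arcs. Its sides are taken in $G+A$, whereas $R(Z)$ always refers to $G$. A side of $Z$ contains the tail of the $p$-th soft arc of $P_a$ if and only if $x_a\ge p$. Hence intersection and union of sides correspond to meet and join.

A \emph{cell} is a sublattice of the mincuts of some $G+A$, given by $A$, the flow, and a system.

\begin{lemma}\label{lem:cells}
The following can be computed in polynomial time:
\begin{enumerate}[(a)]
\item the cell of all mincuts of $G+A$;
\item the least member of a cell that has a side containing a given vertex set $U$, if there is one;
\item for a nonempty cell, a set $A'$ such that the mincuts of $G+A'$ are exactly its members.
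\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be the set of vertices residually reachable from $U\cup\{s\}$. If $t\in M$, then no mincut side contains $U$. Otherwise the mincuts with a side containing $U$ are exactly those above $\delta(M)$. Now (a) follows from Lemma~\ref{lem:systems}(b), and (b) from Lemma~\ref{lem:systems}(a).

For (c), consider all $a$, $b$, and $p$. Add to $A$ the pair from the tail of the $p$-th soft arc of $P_a$ to the tail of the $\varphi_{ab}(p)$-th soft arc of $P_b$, or to $t$ if $\varphi_{ab}(p)=n_b+1$. A mincut side respects these pairs exactly when its vector satisfies the system.
\end{proof}

\begin{lemma}\label{lem:twins}
Let $\tau$ be a partial map from soft arcs to soft arcs such that the tail of $\tau(e)$ is always reachable from the tail of $e$ along crisp arcs. For any cell and any $a\ne b$, the members with $Z_b=\tau(Z_a)$ form a cell that can be computed in polynomial time.
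\end{lemma}
\begin{proof}
Let $Z,Z'$ be two such members, with $Z_a$ not after $Z'_a$ on $P_a$. A side of $Z'$ contains the tail of $Z_a$, and hence the tail of $Z_b$. So $Z_b$ is not after $Z'_b$ on $P_b$. The pairs $(x_a,x_b)$ of such members therefore form a chain, which is a sublattice of $[n_a]\times[n_b]$. We list it by testing each candidate pair with Lemma~\ref{lem:systems}(a), and we add its description from Lemma~\ref{lem:systems}(b) to the system.
\end{proof}

\subsection{From a cover to a partition}

We first describe the members of a cell that have to be discarded.

\begin{lemma}\label{lem:junk}
Let $\cL$ be the cell of all mincuts of $G+A$, where $\lambda(G+A)=k$. The members of $\cL$ that are not minimal cuts of $G$ form a union of $2^{\Oh(k^4\log k)}$ sublattices of $\cL$, which can be computed in time $2^{\Oh(k^4\log k)}|G|^{\Oh(1)}$.
\end{lemma}
\begin{proof}
We cover, by sublattices of non-minimal members, all $Z\in\cL$ that have an arc with its tail outside $R(Z)$. The members with a head that does not reach $t$ in $G-Z$ are covered by the same argument in the reversed network.

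Let $\widehat G$ consist of a lower copy of $G$, an upper copy of $G+A$, and crisp arcs from the lower to the upper copy of each vertex. Its source is the lower $s$ and its sink is the upper $t$. Let $\tau$ map the lower copy of each soft arc to its upper copy.

Apply Theorem~\ref{thm:cover} to $\widehat G$ with budget $2k$. Consider each returned $\widehat A$ whose flow value $\kappa$ satisfies $k\le\kappa<2k$, each set $J\subseteq[\kappa]$ of size $k$, and each map $\pi\colon[\kappa]\setminus J\to J$. Let $\widehat\cC$ consist of the mincuts $\widehat Z$ of $\widehat G+\widehat A$ such that $\widehat Z_a$ is an upper arc for $a\in J$ and $\widehat Z_{\pi(a)}=\tau(\widehat Z_a)$ for $a\notin J$. By Lemma~\ref{lem:twins}, this is a cell.

A side of $\widehat Z\in\widehat\cC$ restricts to a side in each of the two copies. The upper arcs of $\widehat Z$ thus form a member $Z$ of $\cL$, and the lower arcs form a cut of $G$ that is a proper subset of $Z$. So $Z$ is not minimal. Restriction commutes with union and intersection, so the map $\widehat Z\mapsto Z$ preserves meets and joins. Its image is therefore a sublattice of $\cL$. To find the least member of the image with $x_a\ge p$, apply Lemma~\ref{lem:cells}(b) to $\widehat\cC$ and the upper copy of the tail of the $p$-th soft arc of $P_a$. Lemma~\ref{lem:systems}(b) then gives a system for the image.

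Conversely, let $Z\in\cL$ have a tail outside $R(Z)$, and let $X\supseteq R(Z)$ be a side of $Z$. The lower copy of $R(Z)$ and the upper copy of $X$ form a side of $\widehat G$. Its cut consists of the upper copy of $Z$ and the lower copy of a proper subset of $Z$. This side is lean. Indeed, the upper arcs have feeding and escape paths in the upper copy, since $Z$ is a mincut of $G+A$. A lower arc has a feeding path in $R(Z)$, and from its head we can step up and follow the escape path of its upper copy. Hence this cut belongs to one of the cells $\widehat\cC$, and $Z$ belongs to its image.
\end{proof}

Different augmentations may order the same arcs differently. Within a cell that consists of minimal cuts, however, meets and joins are determined by $G$ alone.

\begin{lemma}\label{lem:overlap}
Let $\cC$ and $\cL$ be cells of cuts of size $k$, possibly for different augmentations of $G$. If all members of $\cC$ are minimal cuts of $G$, then $\cC\cap\cL$ is a sublattice of $\cC$ that can be computed in polynomial time.
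\end{lemma}
\begin{proof}
Let $Z,Z'\in\cC\cap\cL$, and let $Z_0$ be the cut of $G$ formed by the arcs leaving $R(Z\cup Z')$. In either cell, the meet is $\delta(X\cap X')$ for sides $X,X'$ of $Z,Z'$. We have $R(Z\cup Z')\subseteq X\cap X'$, and every arc of $Z_0$ belongs to $Z$ or $Z'$. So both meets contain $Z_0$. The meet in $\cC$ is minimal, hence equal to $Z_0$. Both meets have size $k$, so they coincide. The same argument in the reversed network applies to joins. Thus $\cC\cap\cL$ is a sublattice of $\cC$.

For any cut $Z$, a member $Z'$ of either cell has a side containing $R(Z)$ if and only if $R(Z)\subseteq R(Z')$. In particular, $Z\le Z'$ in either cell implies $R(Z)\subseteq R(Z')$. In $\cC$ the converse holds too, because $R(Z)$ contains all tails of $Z$.

By Lemma~\ref{lem:systems}(b), it suffices to find the least member of $\cC\cap\cL$ above a given $Z\in\cC$. If $Z\in\cL$, we are done. Otherwise, use Lemma~\ref{lem:cells}(b) to find the least $Z'\in\cL$ with $R(Z')\supseteq R(Z)$, and then the least $Z''\in\cC$ with $R(Z'')\supseteq R(Z')$. If either does not exist, there is no common member above $Z$. If both exist, the common members above $Z$ are exactly those above $Z''$, and we continue with $Z''$. Here $R(Z')\ne R(Z)$, as otherwise $Z=\delta(R(Z))\subseteq Z'$ and so $Z=Z'\in\cL$. Hence there are at most $|V(G)|$ rounds.
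\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Let $A_1,\dots,A_N$ be the sets from Theorem~\ref{thm:cover} with $\lambda(G+A_i)=k$, and let $\cL_i$ be the cell of all mincuts of $G+A_i$. By Lemmas~\ref{lem:junk} and~\ref{lem:systems}(c), we can partition the members of $\cL_i$ that are minimal in $G$ into $2^{2^{\Oh(k^4\log k)}}$ cells. For each such cell $\cC$, Lemmas~\ref{lem:overlap} and~\ref{lem:systems}(c) partition $\cC\setminus\bigcup_{j<i}\cL_j$ into at most $(k^2+1)^N$ cells. Together, all these cells partition the minimal cuts of size $k$. We discard the empty ones and apply Lemma~\ref{lem:cells}(c).
\end{proof}

\section{Applications}

\subsection{Counting $st$-cuts and skew multicuts}

Theorem~\ref{thm:partition} and Lemma~\ref{lem:sum} count the minimal cuts of size $k$. We count all cuts in the more general setting needed for feedback sets.

An instance of \textsc{Skew Multicut} is a directed multigraph $G$ with soft and crisp arcs, together with vertex sets $S_1\subseteq\dots\subseteq S_r$ and $T_1\supseteq\dots\supseteq T_r$. A \emph{solution} is a set $F$ of soft arcs such that $G-F$ has no path from $S_j$ to $T_j$ for any $j$. Given integer weights $w_e$ on the soft arcs, we put $w(F)=\prod_{e\in F}w_e$.

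\begin{theorem}\label{thm:skew}
The sum of $w(F)$ over all solutions $F$ of size $k$ can be computed in time $2^{2^{(k+r)^{\Oh(1)}}}$ times a polynomial in the size of the input.
\end{theorem}
\begin{proof}
Call $R\subseteq V(G)$ a \emph{$j$-set} if:
\begin{itemize}
\item $S_j\subseteq R$, $R\cap T_j=\emptyset$, and no crisp arc leaves $R$;
\item every vertex of $R$ is reachable from $S_j$ inside $R$;
\item the head of every arc of $\delta(R)$ reaches $T_j$ outside $R$.
\end{itemize}
A \emph{tower} is a sequence of distinct pairs $(j_1,R_1),\dots,(j_q,R_q)$ such that $j_1\le\dots\le j_q$ take all values in $[r]$, each $R_c$ is a $j_c$-set, and $R_1\subseteq\dots\subseteq R_q$. Its \emph{support} is $\bigcup_c\delta(R_c)$ and its \emph{sign} is $(-1)^{q-r}$.

\begin{claim}\label{cl:tower}
For every set $F$ of soft arcs, the signs of the towers with support contained in $F$ sum to $1$ if $F$ is a solution, and to $0$ otherwise.
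\end{claim}
\begin{proof}
Let $\cR_j$ be the family of $j$-sets $R$ with $\delta(R)\subseteq F$. If $F$ is not a solution, then some $\cR_j$ is empty and there are no towers to sum over.

Let $F$ be a solution. Let $Y_j$ be the set of vertices that reach $T_j$ in $G-F$, and let $R_j^*$ be the set of vertices reachable from $S_j$ in $G-Y_j$. All arcs leaving $R_j^*$ enter $Y_j$ and so belong to $F$. It follows that $R_j^*\in\cR_j$. Any $R\in\cR_i$ with $i\le j$ avoids $T_j$ and is left only by arcs of $F$, so it avoids $Y_j$. Its vertices are reachable from $S_i\subseteq S_j$ inside $R$. Hence $R\subseteq R_j^*$.

Fix the pairs of a tower with $j_c<r$. The remaining pairs form an arbitrary nonempty chain among the members of $\cR_r$ that contain all the fixed sets. These members have a largest one, $R_r^*$. Adding or removing $R_r^*$ pairs up all such chains except $\{R_r^*\}$, and it reverses the sign. So the sum equals the corresponding sum for $r-1$, and we finish by induction.
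\end{proof}

Work in the ring $\mathbb{Z}[z]/(z^{k+1})$, and put $y_e=w_ez/(1+w_ez)$. Summing Claim~\ref{cl:tower} over all $F$ with the weights $w(F)z^{|F|}$ gives
\begin{equation}\label{eq:gf}
\sum_{F\text{ solution}}w(F)z^{|F|}\ =\ \prod_{e\text{ soft}}(1+w_ez)\ \cdot\sum_{\text{towers}}(-1)^{q-r}\prod_{e\in\text{support}}y_e .
\end{equation}
Only towers with support of size at most $k$ contribute. If $j_c=j_{c+1}$, then some arc of $\delta(R_c)$ has its head in $R_{c+1}$, and this arc leaves no later set. A contributing tower therefore has $q\le r+k$. We treat each sequence $j_1,\dots,j_q$ separately.

Let $\widehat G$ be the network that consists of copies $G^1,\dots,G^q$ of $G$, new vertices $s$ and $t$, and the following crisp arcs: $(v^c,v^{c+1})$ for all $v$ and $c<q$, $(s,v^c)$ for $v\in S_{j_c}$, and $(v^c,t)$ for $v\in T_{j_c}$.

\begin{claim}
Taking the copy of $\delta(R_c)$ in $G^c$, for every $c$, is a bijection from the sequences $R_1\subseteq\dots\subseteq R_q$ of $j_c$-sets to the minimal cuts of $\widehat G$.
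\end{claim}
\begin{proof}
For such a sequence, $s$ and the copies of the sets $R_c$ form a lean side, all of whose vertices are reachable from $s$ inside it. So its cut is minimal and determines the sequence.

Conversely, let $Z$ be a minimal cut of $\widehat G$, and let $R_c$ be the part of $R(Z)$ in $G^c$. Because of the crisp arcs, these sets are nested, and $R_c$ contains $S_{j_c}$ and avoids $T_{j_c}$. A path from $s$ to $v^c$ inside $R(Z)$ visits only copies with index at most $c$. It projects to a walk from $S_{j_c}$ to $v$ inside $R_c$. An escape path from $v^c$ visits only copies with index at least $c$. It projects to a walk from $v$ to $T_{j_c}$ outside $R_c$. Thus $R_c$ is a $j_c$-set, and $Z=\delta(R(Z))$ is the image of the sequence.
\end{proof}

A $j$-set $R$ is determined by $\delta(R)$. So a minimal cut of $\widehat G$ represents a tower exactly when it has different arc sets in $G^c$ and $G^{c+1}$ whenever $j_c=j_{c+1}$. It then contributes the product of $y_e$ over the distinct arcs $e$ of which it contains a copy. Only cuts of size $\kappa\le kq$ matter, and the case $\kappa=0$ is evaluated directly.

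For each $1\le\kappa\le kq$, partition the minimal cuts of size $\kappa$ into cells by Theorem~\ref{thm:partition}. Refine each cell so that, for every coordinate $a$, the copy $G^c$ containing $Z_a$ is fixed. Refine it further, using Lemmas~\ref{lem:twins} and~\ref{lem:systems}(c), so that for any two coordinates $a,b$ in different copies it is fixed whether $Z_a$ and $Z_b$ are copies of the same arc. Here $\tau$ maps the arcs of the earlier copy to those of the later one.

In each resulting cell, either all members represent towers or none does. In the first case the contribution is a product of one factor per coordinate: $y_e$ for the first copy of an arc $e$, and $1$ for its other copies. Lemma~\ref{lem:sum} sums these products. This evaluates~\eqref{eq:gf}, and we output the coefficient of $z^k$. All integers involved have bit length polynomial in $k+r$ and the size of the input.
\end{proof}

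The case $r=1$ with unit weights completes the proof of Theorem~\ref{thm:main}(i). For Corollary~\ref{cor:uncut}, let $N(T')$ be the number of sets of $k$ arcs that separate $s$ from $T'$. By inclusion--exclusion, the required number is $\sum_{U'\subseteq U}(-1)^{|U'|}N(T\cup U')$.

\subsection{Counting directed feedback sets}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
We count the sets $F$ of $k$ soft arcs such that $G-F$ is acyclic. The vertex version reduces to this by splitting each vertex into a soft arc and making the original arcs crisp.

Chen et al.~\cite{CLLOR} showed that in time $4^kk!\,|G|^{\Oh(1)}$ one can find a feedback vertex set $Q$ of size at most $k$, or conclude that there is none. In the latter case the answer is $0$, since the tails of any $F$ would form such a set. We may assume that $Q\neq\emptyset$.

Obtain $G'$ by splitting each $v\in Q$ into $v^{\mathrm{out}}$, which takes the outgoing arcs, and $v^{\mathrm{in}}$, which takes the incoming arcs. Let $\Gamma_F$ be the directed graph on $Q$ that has an arc $(u,v)$, possibly a loop, whenever $u^{\mathrm{out}}$ reaches $v^{\mathrm{in}}$ in $G'-F$. Every cycle of $G$ meets $Q$. So $G-F$ is acyclic if and only if $\Gamma_F$ is.

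Say that an ordered partition $(Q_1,\dots,Q_r)$ of $Q$ into nonempty sets \emph{fits} a directed graph $\Gamma$ on $Q$ if every arc of $\Gamma$ leads to a part with a strictly smaller index. Then
\begin{equation}\label{eq:acyclic}
\sum_{(Q_1,\dots,Q_r)\text{ fits }\Gamma}(-1)^{|Q|-r}=\begin{cases}1&\text{if $\Gamma$ is acyclic,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, no partition fits a graph with a cycle. In a nonempty acyclic graph, $Q_1$ can be any nonempty set of sinks. By induction the sum equals $\sum_{Q_1}(-1)^{|Q_1|-1}=1$.

A partition fits $\Gamma_F$ exactly when $F$ is a solution of the \textsc{Skew Multicut} instance on $G'$ with
\[S_j=\{v^{\mathrm{out}}\mid v\in Q_1\cup\dots\cup Q_j\},\qquad T_j=\{v^{\mathrm{in}}\mid v\in Q_j\cup\dots\cup Q_r\}.\]
Summing~\eqref{eq:acyclic} over all $F$ of size $k$ therefore expresses the answer as a signed sum of at most $k^k$ numbers. Each of them is computed by Theorem~\ref{thm:skew} with $r\le k$.
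\end{proof}

\subsection{Reachability under failures}

\begin{proof}[Proof of Corollary~\ref{cor:oracle}]
Assume that $s$ reaches $t$ in $G$. Take the family $\cA$ of Theorem~\ref{thm:cover}, and keep the sets $A$ with $\lambda(G+A)\le k$. As observed in~\cite{ACPPS}, a set $F$ of at most $k$ arcs is a cut if and only if it contains a mincut of some $G+A$.

For each $A$, store the system of Lemma~\ref{lem:cells}(a), which consists of at most $k^2$ tables of length at most $n$. For each flow path and each vertex, store also the soft arc of the path that starts at this vertex, if any, together with its number. Given $F$, we look up which of its arcs lie on which paths. We then test each of the at most $2^k$ choices of one arc per path against the tables.
\end{proof}

\subsection{Hardness of counting for \textsc{Chain SAT}}\label{ss:hard}

In \textsc{$3$-Chain SAT}, the soft arcs of a network are partitioned into \emph{bundles}, each of which is a path with at most three arcs. We consider the sets of $k$ bundles whose union is a cut.

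\begin{theorem}
Unless $\mathrm{FPT}=W[1]$, these sets cannot be counted in FPT time parameterized by $k$.
\end{theorem}
\begin{proof}
In \textsc{Split Paired Cut} we are given two undirected graphs $G_1,G_2$ with terminals $s_i,t_i\in V(G_i)$, and disjoint pairs $(e_1,e_2)\in E(G_1)\times E(G_2)$. The question is whether deleting at most $k$ pairs separates $s_i$ from $t_i$ in both graphs. This problem is $W[1]$-hard~\cite{DJOOW}. We may ask for exactly $k$ pairs.

Replace each unpaired edge by two opposite crisp arcs. Replace each paired edge $uv$ by a new soft arc $(x,y)$ and crisp arcs $(u,x)$, $(v,x)$, $(y,u)$, $(y,v)$. Identify $t_1$ with $s_2$, and put $s=s_1$ and $t=t_2$. For each pair, add an arc from the head of the soft arc of $e_2$ to the tail of the soft arc of $e_1$, and make these three arcs a bundle.

Every path from $s$ to $t$ passes through $t_1$. It uses none of the last added arcs, since it would then have to pass through $t_1$ again. So a set of bundles is a cut exactly when it separates the terminals of $G_1$ \emph{or} those of $G_2$. Theorem~\ref{thm:skew} counts the sets that work for $G_1$, and those that work for $G_2$. Given the size of the union of these two families, we obtain the size of their intersection, which decides the instance.
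\end{proof}

\end{document}
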